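# Symmetry breaking between arbitrary vector bundles over spheres and projective spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify and construct the differential symmetry breaking operators between arbitrary irreducible homogeneous vector bundles, at all parameters, for $\mathbb{RP}^n\supset\mathbb{RP}^{n-1}$ and for the conformal spheres $S^n\supset S^{n-1}$. For spheres we also classify the non-local operators. We deduce the branching multiplicities for all pairs of irreducible representations of $\mathrm{Spin}(n+1,1)$ and $\mathrm{Spin}(n,1)$. The multiplicity between two bundles jumps only when they belong to the BGG complexes of finite-dimensional representations $F\supset F'$.

## 1. Introduction

Put $d=n-1$. We consider two settings.

* **(P)** $G=GL(n+1,\mathbb R)\supset G'=GL(n,\mathbb R)$, acting on $G/P=\mathbb{RP}^n\supset G'/P'=\mathbb{RP}^{d}$, with $n\ge2$.
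* **(C)** The connected groups $G=\mathrm{Spin}(n+1,1)\supset G'=\mathrm{Spin}(n,1)$, acting on $G/P=S^n\supset G'/P'=S^{d}$, with $n\ge3$.

A *symmetry breaking operator* (SBO) is a continuous $G'$-map from a representation of $G$ to one of $G'$. A central problem of Kobayashi's programme is to classify the SBOs between sections of irreducible homogeneous bundles over $G/P$ and $G'/P'$.

### Previous results

In (P), Frahm–Weiske [FW] treated two line bundles. Kubo [Ku] classified the differential SBOs whose source is a line bundle.

In (C), the classification was known for line bundles [Ju, KOSS, KS1], differential forms [KKP, FJS, KS2] and spinors [FØ]. For general bundles, Kobayashi–Speh [KS2] proved existence, generic uniqueness and a localness theorem. Their classification scheme leaves two things to be determined: the differential SBOs, and the zeros of a holomorphic family of integral operators. Pérez-Valdés [PV] classified the differential SBOs for further bundles when $n=3$, and records the general problem as open even for $n=3$.

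For irreducible representations, [KS2] treats trivial infinitesimal character and conjectures the answer for the infinitesimal characters of any finite-dimensional pair $F\supset F'$. Generic packets of special orthogonal groups are covered by the Gross–Prasad conjecture; see [Ch]. Kobayashi [Ko2] recently proved that multiplicities are constant on certain regions of nonsingular infinitesimal characters, which reduces their computation to one point in each region.

### Notation

Let $\mathbb N=\{0,1,\dots\}$. For a statement $A$, let $[A]$ be $1$ if $A$ holds and $0$ otherwise. Write $x\succ y$ if $x-y\in\frac12+\mathbb N$. Put $(r,s)=(n,d)$ in (P), and $(r,s)=(\lfloor n/2\rfloor,\lfloor d/2\rfloor)$ in (C).

The complexified Lie algebras $\mathfrak g=\mathfrak n_-\oplus\mathfrak l\oplus\mathfrak n_+$ and $\mathfrak g'=\mathfrak n'_-\oplus\mathfrak l'\oplus\mathfrak n'_+$ are graded in degrees $-1,0,1$ by one element $Z\in\mathfrak g'$. In standard coordinates write
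$$\alpha=(a_0;a)=(a_0;a_1,\dots,a_r),\qquad \beta=(b_0;b)=(b_0;b_1,\dots,b_s),$$
where the zeroth coordinate is the value on $Z$. Let $E_\alpha$ and $E'_\beta$ be the finite-dimensional irreducible $\mathfrak l$- and $\mathfrak l'$-modules of highest weights $\alpha-\rho_{\mathfrak g}$ and $\beta-\rho_{\mathfrak g'}$. Put
$$M(\alpha)=U(\mathfrak g)\otimes_{U(\mathfrak p)}E_\alpha,\qquad \Delta(\beta)=U(\mathfrak g')\otimes_{U(\mathfrak p')}E'_\beta .$$

Let $I(\alpha)$ and $J(\beta)$ be the spaces of smooth sections of the bundles with fibres $V=E_\alpha^*$ and $W=(E'_\beta)^*$. In (C), the parameters of [KS2] are $\lambda=\frac n2-a_0$ and $\nu=\frac d2-b_0$.

Write $b\prec a$ for the classical interlacing condition
$$a_1\succ b_1\succ a_2\succ b_2\succ\cdots,$$
where in (C) the last term of the chain is replaced by its absolute value. In (C) this says that $W$ occurs in $V|_{\mathrm{Spin}(d)}$. Put
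$$\Phi(\alpha)=\{\beta:\ b\prec a,\ a_0\succ b_0\}.$$

Let $F$ be a finite-dimensional irreducible $\mathfrak g$-module of highest weight $(f_0,\dots,f_r)-\rho_{\mathfrak g}$. Its *BGG parameters* are
$$\alpha_k=(f_k;f_0,\dots,\widehat{f_k},\dots,f_r)\quad(0\le k\le r),\qquad\text{of degree }k,$$
and, in (C), also the parameters $\bar\alpha_k$, of degree $n-k$. The bar changes the sign of the zeroth coordinate, and also that of the last coordinate if $n$ is even. For a finite-dimensional irreducible $\mathfrak g'$-module $F'$ of highest weight $(c_0,\dots,c_s)-\rho_{\mathfrak g'}$, define $\beta_j$ and $\bar\beta_j$ in the same way, with $d$ in place of $n$.

**Definition.** Two infinitesimal characters of $\mathfrak g$ and $\mathfrak g'$ are *linked* if they are those of such modules $F,F'$ with $F'\subset F|_{\mathfrak g'}$. Equivalently, $f_0\succ c_0\succ f_1\succ\cdots$, with the same convention on the last term. A pair $(\alpha,\beta)$ has *type* $(k,j)$ if its infinitesimal characters are linked, $\alpha$ has degree $k$, and $\beta$ has degree $j$.

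### New results

By the duality theorem [KP],
$$\delta(\alpha,\beta)=\dim\operatorname{Hom}_{\mathfrak g'}(\Delta(\beta),M(\alpha))$$
is the dimension of the space of $\mathfrak g'$-covariant differential operators from $I(\alpha)$ to $J(\beta)$ on the open Bruhat cell. In (C) these are exactly the differential SBOs.

**Theorem A.** *In both settings and for all $\alpha,\beta$,*
$$\delta(\alpha,\beta)=[\beta\in\Phi(\alpha)]+[(\alpha,\beta)\text{ has type }(k,k+1)\text{ for some }k].$$
*The value $2$ occurs exactly in (C), in type $(s,s+1)$.*

We also construct bases. They consist of the operators $D(\alpha,\beta)$ of §3 and their compositions with BGG operators.

In (P) we have $\delta\le1$. So for each $P$-structure on $V$, exactly one choice of sign characters on $W$ makes a given nonzero operator $G'$-covariant. For a line bundle, Kubo's operators $\mathbb D_{(m,\ell)}$ with $\ell\geq1$ are those of type $(0,1)$.

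From now on in this section we are in (C). Representations are smooth, admissible, of finite length and of moderate growth. Put $h(\Pi,\pi)=\dim\operatorname{Hom}_{G'}(\Pi,\pi)$ and $h(\alpha,\beta)=h(I(\alpha),J(\beta))$.

**Theorem B.** *For all $\alpha,\beta$,*
$$h(\alpha,\beta)=2\,[b\prec a]+[(\alpha,\beta)\text{ has type }(k,k)\text{ or }(k,k+1)\text{ for some }k].$$

The factor $2$ comes from the two hemispheres. A basis is described in §6.

We recall the irreducible representations of $G$ ([Hi, Co]; see also [KS2]). Each one embeds in some $I(\alpha)$. For each $F$ there are exact sequences
$$0\to\Pi_k\to I(\alpha_k)\to\Pi_{k+1}\to0,\qquad 0\to\Pi_{k+1}\to I(\bar\alpha_k)\to\Pi_k\to0\qquad(0\le k\le r).\tag{1.1}$$
Here $\Pi_0=F^*$, and $\Pi_1,\dots,\Pi_r$ are irreducible and infinite-dimensional. For $n$ even, $\Pi_{r+1}=0$. For $n$ odd, $\Pi_{r+1}$ is a sum $\Pi^+\oplus\Pi^-$ of two discrete series.

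Every other $I(\alpha)$ is irreducible, unless $n$ is odd, $a_0=0$ and $a\in\mathbb Z^r$. In that case it is a sum $\Pi^+\oplus\Pi^-$ of two limits of discrete series. In both cases, conjugation by a reflection exchanges $\Pi^+$ and $\Pi^-$. The same facts hold for $G'$, where we write $\pi_j$ and $\pi^\pm$.

Let $K'\cong\mathrm{Spin}(n)$ be maximal compact in $G'$, and let $\bar V$ be the twist of the $\mathrm{Spin}(n)$-module $V$ by a reflection. Put
$$H_i(\Pi,\pi)=H_i(\mathfrak g',K';\Pi\,\widehat\otimes\,\pi^\vee).$$
These groups are the homological form of the Ext groups of branching theory [Pr, WZ].

**Theorem C.** *Let $\Pi$ and $\pi$ be irreducible representations of $G$ and $G'$.*

1. *Suppose their infinitesimal characters are linked, so that $\Pi$ is a summand of some $\Pi_k$ and $\pi$ of some $\pi_j$. Then $h(\Pi,\pi)=[\,j\in\{k-1,k\}\,]$.*
2. *Otherwise $H_i(\Pi,\pi)=0$ for all $i>0$. On representations with these infinitesimal characters, $h$ is additive in both variables, and*
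$$h(I(\alpha),\pi)=[\pi|_{K'}:V]+[\pi|_{K'}:\bar V],\qquad h(\Pi_0,\pi)=0,\qquad h(\Pi^+,\pi)=h(\Pi^-,\pi).$$

In case 2, (1.1) gives $h(\Pi_k,\pi)=\sum_{i<k}(-1)^{k-1-i}h(I(\alpha_i),\pi)$. Thus Theorem C determines every multiplicity. Part 1 is the conjecture of Kobayashi–Speh mentioned above, in its form for connected groups. We do not track the extra sign characters of $O(n+1,1)$, and we do not treat non-local operators in (P).

The proofs rest on two new steps. The first is a local cohomology argument showing that a restricted generalized Verma module is cofree over $U(\mathfrak n'_+)$ outside the linked blocks (§4). The second compares the poles of singular vectors with the zeros of a Harish-Chandra $C$-function (§6).

## 2. Known facts on generalized Verma modules

We use the following results; see [BC], [ES] and [Hu, Ch. 9].

**(F1)** Let $M_k$ be the sum of the $M(\alpha)$ over the BGG parameters of $F$ of degree $k$. There is an exact sequence $0\to M_n\to\dots\to M_0\to F\to0$. In (C) with $n$ odd there are also exact sequences $0\to L_{k+1}\to M_k\to L_k\to0$, where $L_k$ is the simple quotient of $M_k$ and $L_{n+1}=0$.

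**(F2)** Let $\beta,\gamma$ be BGG parameters of $F'$, of degrees $j,k$. Then $\operatorname{Hom}(\Delta(\beta),\Delta(\gamma))$ is one-dimensional in the following cases and zero otherwise:

* $\beta=\gamma$;
* $j=k+1$;
* in (C) with $d$ even, $j=d-k>k$.

**(F3)** In (C), suppose that $b_0<0$, that $b_0-b_1\in\mathbb Z+\frac d2$, and, if $d$ is even, that $-b_0\ge|b_s|$. Then $\operatorname{Hom}(\Delta(\beta),\Delta(\bar\beta))\ne0$.

The maps in (F3) generalize the conformal powers of the Laplace and Dirac operators. The cases not contained in (F2) also follow from Jantzen's simplicity criterion.

## 3. Verma flags and the construction of operators

For a $\mathfrak g'$-module $X$, put $\operatorname{Sing}_\beta X=\operatorname{Hom}_{\mathfrak g'}(\Delta(\beta),X)$.

Let $x_1,\dots,x_n$ be the standard coordinates centred at the base point $o$, in which the hypersurface is $x_n=0$. Then $M(\alpha)=\mathbb C[\xi_1,\dots,\xi_n]\otimes E_\alpha$ is the space of distributions on $I(\alpha)$ supported at $o$, with $\xi_i$ corresponding to $\partial/\partial x_i$. We have $U(\mathfrak n'_-)=\mathbb C[\xi_1,\dots,\xi_d]$.

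Let $M^{\le m}$ consist of the elements of degree at most $m$ in $\xi_n$. It is generated over $U(\mathfrak n'_-)$ by the $\mathfrak p$-stable space of elements of total degree at most $m$. Hence it is a $\mathfrak g'$-submodule. The quotient $M^{\le m}/M^{\le m-1}$ is freely generated over $U(\mathfrak n'_-)$ by $\xi_n^m\otimes E_\alpha$, on which $\mathfrak n'_+$ acts by zero. Classical branching therefore gives (compare [Ko1])
$$M^{\le m}/M^{\le m-1}\cong\bigoplus_{b\prec a}\Delta(a_0-\tfrac12-m;\,b).\tag{3.1}$$

The eigenspaces of $Z$ are finite-dimensional, so $M(\alpha)$ is the direct sum of its components $M(\alpha)_\chi$ of generalized $\mathfrak g'$-infinitesimal character $\chi$. By (3.1), $M(\alpha)_\chi$ has a finite filtration whose quotients are the $\Delta(\gamma)$ with $\gamma\in\Phi(\alpha)$ of infinitesimal character $\chi$, each occurring once. We call this its *flag*. In particular,
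$$\delta(\alpha,\beta)\le\sum_{\gamma\in\Phi(\alpha)}\dim\operatorname{Hom}(\Delta(\beta),\Delta(\gamma)).\tag{3.2}$$

**Construction.** We use the familiar device of a Casimir projector. Fix $b\prec a$ and $m\in\mathbb N$. Let $\beta=(t;b)$ and $\alpha=(t+m+\frac12;a)$ vary with $t\in\mathbb C$, and fix the inclusion $\iota$ of the $b$-component into $E_\alpha$. Write $|b|^2=\sum_{i\geq1} b_i^2$. Let $\Omega$ be the Casimir element of $\mathfrak g'$, normalized to act on $\Delta(\beta)$ by $b_0^2+|b|^2$. Put
$$v_m(t)=\prod_{j=1}^m\prod_{b'\prec a}\frac{\Omega-(t+j)^2-|b'|^2}{t^2+|b|^2-(t+j)^2-|b'|^2}\ \cdot\ \frac{\xi_n^m}{m!}\,\iota .\tag{3.3}$$

Each denominator has degree one in $t$, so $v_m$ is a rational function of $t$. The product annihilates $M^{\le m-1}$. Hence, away from the zeros of the denominators, $v_m(t)$ lies in $\operatorname{Sing}_\beta M(\alpha)$ and is congruent to $\xi_n^m\iota/m!$ modulo $M^{\le m-1}$. For such $t$ it spans $\operatorname{Sing}_\beta M(\alpha)$, because the eigenvalue $t^2+|b|^2$ of $\Omega$ does not occur in $M^{\le m-1}$.

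For $\beta\in\Phi(\alpha)$, let $p(\alpha,\beta)\ge0$ be the order of the pole of $v_m$ at $t=b_0$, and define
$$D(\alpha,\beta)=\lim_{t\to b_0}(t-b_0)^{p(\alpha,\beta)}v_m(t).$$
This is a nonzero element of $\operatorname{Sing}_\beta M(\alpha)$. Thus
$$\delta(\alpha,\beta)\ge[\beta\in\Phi(\alpha)].\tag{3.4}$$

**The shift map.** In (C), the linear form defining the equator is a $G'$-invariant section of a line bundle, given by $x_n$ in our coordinates. Multiplication by it maps $I(a_0-1;a)$ to $I(a_0;a)$. Its transpose is a surjective $\mathfrak g'$-map
$$\tau=\partial/\partial\xi_n:\ M(a_0;a)\to M(a_0-1;a).$$
We have $\ker\tau^e=M^{\le e-1}$. By the uniqueness above, $\tau v_m(t)=v_{m-1}(t)$.

## 4. A freeness theorem

**Proposition 1.** *Suppose that the infinitesimal character of $M(\alpha)$ is not linked to $\chi$. Then the graded dual of $M(\alpha)_\chi$ is a free $U(\mathfrak n'_+)$-module. Consequently $H^i(\mathfrak n'_+,M(\alpha)_\chi)=0$ for $i>0$, and $\delta(\alpha,\beta)=[\beta\in\Phi(\alpha)]$ for every $\beta$ of infinitesimal character $\chi$.*

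*Proof.* Let $Y$ be the graded dual of $M(\alpha)$, and let $Y'$ be the $\mathfrak g'$-direct summand dual to $M(\alpha)_\chi$. Write
$$T=U(\mathfrak n_+)=\mathbb C[\eta_1,\dots,\eta_n],\qquad T'=U(\mathfrak n'_+)=\mathbb C[\eta_1,\dots,\eta_d],$$
with graded maximal ideals $\mathfrak m$ and $\mathfrak m'$. The modules $Y$ and $Y'$ have finite length over $\mathfrak g$ and $\mathfrak g'$, and their simple factors are generated by their lowest $Z$-eigenspaces. So they are finitely generated over $T$ and $T'$ respectively.

By the Auslander–Buchsbaum formula, $Y'$ is free once we show that the local cohomology $H^i_{\mathfrak m'}(Y')$ vanishes for $i<d$. We refer to [BH] for the commutative algebra.

*Step 1: local cohomology carries an action of $\mathfrak g$.* Each $\operatorname{ad}\eta_i$ is locally nilpotent on $U(\mathfrak g)$. Hence the localizations of $Y$ at products of the $\eta_i$ are Ore localizations. They are $\mathfrak g$-modules with the infinitesimal character of $Y$. The Čech complexes then show that $H^i_{\mathfrak m}(Y)$ and $H^i_{\mathfrak m'}(Y)$ are such modules too. They also give an exact sequence of $\mathfrak g$-modules
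$$H^{i-1}_{\mathfrak m'}(Y[\eta_n^{-1}])\to H^i_{\mathfrak m}(Y)\to H^i_{\mathfrak m'}(Y)\to H^i_{\mathfrak m'}(Y[\eta_n^{-1}]).\tag{4.1}$$
The same construction over $\mathfrak g'$ shows that $H^i_{\mathfrak m'}(Y')$ is a $\mathfrak g'$-summand of $H^i_{\mathfrak m'}(Y)$, with generalized infinitesimal character dual to $\chi$.

*Step 2: it is finite-dimensional in low degrees.* The support of $\operatorname{Ext}^q_T(Y,T)$ in $\operatorname{Spec}T=\mathbb C^n$ has codimension at least $q$. It is stable under the connected complex Levi group. The nonzero orbits of this group are the open orbit and, in (C), the punctured null cone, which has codimension one. Two conclusions follow.

First, $Y$ is locally free on the open orbit. This orbit contains the punctured axis $\eta_1=\dots=\eta_d=0$, $\eta_n\ne0$. Since $\eta_1,\dots,\eta_d$ is a regular sequence, the outer terms of (4.1) vanish for $i<d$.

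Second, $\operatorname{Ext}^q_T(Y,T)$ is finite-dimensional for $q\ge2$. By graded local duality, $H^i_{\mathfrak m}(Y)$ is finite-dimensional for $i\le n-2$, that is, for $i<d$.

*Step 3: conclusion.* For $i<d$ we now know that $H^i_{\mathfrak m'}(Y)$ is a finite-dimensional $\mathfrak g$-module with the infinitesimal character of $Y$. If its summand $H^i_{\mathfrak m'}(Y')$ were nonzero, the two infinitesimal characters would be linked. So $Y'$ is free, and the vanishing of $\mathfrak n'_+$-cohomology follows by duality.

As $\mathfrak l'$-characters, freeness gives $\operatorname{ch}Y'=\operatorname{ch}T'\cdot\operatorname{ch}(Y'/\mathfrak m'Y')$. The flag gives $\operatorname{ch}Y'=\operatorname{ch}T'\cdot\sum_\gamma\operatorname{ch}(E'_\gamma)^*$, summed over its members $\gamma$. Hence
$$M(\alpha)_\chi^{\mathfrak n'_+}=(Y'/\mathfrak m'Y')^*\cong\bigoplus_\gamma E'_\gamma .\qquad\square$$

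## 5. Proof of Theorem A

By Proposition 1 we may assume that $(\alpha,\beta)$ has a type $(k,j)$. Let $\chi$ be the infinitesimal character of $F'$, and put $X=M(\alpha)_\chi$.

Deleting $f_i$ and $c_l$ from the chain $f_0\succ c_0\succ f_1\succ\cdots$ leaves an interlacing chain exactly when these two terms are adjacent. Therefore
$$\text{for }\alpha\in\{\alpha_i,\bar\alpha_i\},\ \beta\in\{\beta_l,\bar\beta_l\}:\qquad b\prec a\iff l\in\{i-1,i\}.\tag{5.1}$$
Imposing $a_0\succ b_0$ as well, we find that the flag of $X$ consists of all BGG parameters of $F'$ of the following degrees:
$$\begin{cases}k&\text{in (P), and in (C) if }k\ge n/2,\\ k,\ d-k,\ d-k+1&\text{in (C) if }k<n/2,\text{ that is, if }k\le s.\end{cases}\tag{5.2}$$
Degrees exceeding $d$ are omitted. In particular, both brackets in Theorem A equal $1$ exactly in (C), in type $(s,s+1)$.

Let $\gamma$ have degree $k$. By (F2), $\Delta(\gamma)$ has no nonzero map to any other member of the flag. So $D(\alpha,\gamma)$ has nonzero leading coefficient in $\xi_n$. Thus
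$$p(\alpha,\gamma)=0\quad\text{in type }(k,k),\tag{5.3}$$
and $D(\alpha,\gamma)$ maps $\Delta(\gamma)$ isomorphically onto the corresponding summand of (3.1). In particular it is injective. Composing it with the map of (F2) gives
$$\delta(\alpha,\beta)\ge[j=k+1].\tag{5.4}$$

In the first line of (5.2), $X$ is zero or a single generalized Verma module, and the theorem follows from (F2). It remains to treat (C) with $k\le s$.

### The case $d$ odd

A power of $\tau$ maps $M(\alpha)$ onto $M(\alpha')$, where $\alpha'=(|f_{k+1}|;a)$. Its kernel on $X$ is $\Delta(\beta_k)$. Since $f_{k+1}$ is an entry of $a$, the parameter $\alpha'$ is singular. So Proposition 1 applies to $M(\alpha')_\chi=X/\Delta(\beta_k)$. Together with (F2), this gives
$$\delta(\alpha,\beta)\le[j=k]+[j=k+1]+[\,j\in\{d-k,d-k+1\}\,].$$
This is the required upper bound. By (3.4) and (5.4) it is attained, except possibly in type $(s,s+1)$.

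In that type, $M_{s+1}$ has two summands, and by (5.2) each has $\chi$-component $\Delta(\beta)$. So (F1) gives an exact sequence
$$(M_{s+2})_\chi\to\Delta(\beta)\oplus\Delta(\beta)\to X .$$
By (5.2), all $Z$-eigenvalues of the first term are smaller than the top eigenvalue of $\Delta(\beta)$. Hence the two maps $\Delta(\beta)\to X$ are linearly independent, and they form a basis.

### The case $d$ even

The lower bound follows from (3.4) and (5.4), except in type $(s,s+1)$. In that type $X$ contains $\Delta(\beta_s)$ and $\Delta(\bar\beta_s)$. Their sum is direct, because they map isomorphically onto different summands in (3.1). Each receives a nonzero map from $\Delta(\beta)$, so $\delta\ge2$.

For the upper bound, let $\alpha'$ be any BGG parameter and $L$ the simple quotient of $M(\alpha')$. We claim that
$$\dim\operatorname{Sing}_\beta L\le[\beta\in\Phi(\alpha')].\tag{5.5}$$
Choose a compact real form of $\mathfrak g$ which contains $iZ$ and meets $\mathfrak g'$ in a compact real form. The Hermitian Shapovalov form on $L$ is invariant under it and nondegenerate. The space $L^{\mathfrak n'_+}$ is the orthogonal complement of $\mathfrak n'_-L$. So $E'_\beta$ has the same multiplicity in $L^{\mathfrak n'_+}$ and in $L/\mathfrak n'_-L$. The latter is a quotient of
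$$M(\alpha')/\mathfrak n'_-M(\alpha')=\bigoplus_{\gamma\in\Phi(\alpha')}E'_\gamma,$$
which proves (5.5).

Let $\alpha^+$ be the BGG parameter of degree $k+1$. By (F1) and (5.5),
$$\delta(\alpha,\beta)\le[\beta\in\Phi(\alpha)]+[\beta\in\Phi(\alpha^+)].$$
By (5.2) this is the required bound, except in two cases, both with $k<s$.

* Suppose $j=d-k-1\ne k+1$. Then (3.2) and (F2) give $\delta=0$.
* Suppose $j=d-k$. Then $\operatorname{Sing}_\beta L_k=0$. For $k=0$ this holds because $L_0=F$. For $k>0$ we have $L_k\subset M_{k-1}$, and $\operatorname{Sing}_\beta M_{k-1}=0$ by (3.2), (5.2) and (F2). Hence $\delta\le\dim\operatorname{Sing}_\beta L_{k+1}\le1$.

This proves Theorem A. $\square$

## 6. Proof of Theorem B

We are now in (C), so $P'=\mathrm{Spin}(d)AN'$. Let $\sigma$ be the action of $\mathrm{Spin}(n)$ on $V$, and write $\sigma(-1)=(-1)^\varepsilon$.

### 6.1. Reduction to a residue

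This subsection adapts the kernel method of [KS1, KS2] to spin groups.

By Frobenius reciprocity, an SBO is a $P'$-equivariant distribution $I(\alpha)\to W$. It is differential exactly when it is supported at $o$.

Trivialize the bundle over $S^n\setminus\{o\}\cong N\cong\mathbb R^n$, with coordinates $y$, using a Weyl element that commutes with $\mathrm{Spin}(d)$. There $N'$ translates $y_1,\dots,y_d$, and $A$ acts by dilations. So the equivariant distributions on $S^n\setminus\{o\}$ are
$$u(y_n)\,\mathrm{pr},\qquad \mathrm{pr}\in\operatorname{Hom}_{\mathrm{Spin}(d)}(V,W),\quad u\in\mathcal D'(\mathbb R)\text{ homogeneous of degree }z=\lambda+\nu-n.\tag{6.1}$$

If $b\not\prec a$, every SBO is therefore differential. Type $(k,k)$ cannot then occur, by (5.2), so Theorem B follows from Theorem A.

Assume $b\prec a$, and let $\mathrm{pr}$ be the projection onto $W\subset V$. For every $z$, the distributions
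$$u^z_\kappa(y)=\frac{|y|^z(\operatorname{sgn}y)^\kappa}{\Gamma\big(\frac{z+1+\kappa}2\big)}\qquad(\kappa=0,1)$$
form a basis of the homogeneous distributions of degree $z$. They are entire in $z$.

The change of coordinates from $x$ to $y$ is the inversion composed with the reflection in $x_n=0$. Its derivative is $|x|^{-2}$ times the rotation covered by the Clifford product $e_n^{-1}x/|x|$. So, up to a nonzero constant, $u^z_\kappa(y_n)\,\mathrm{pr}$ becomes
$$Q_\kappa(x)=u^z_\kappa(x_n)\,|x|^{-2\nu}\ \mathrm{pr}\circ\sigma(e_n^{-1}x/|x|)\qquad(x\ne0).$$
This distribution has parity $(-1)^{\kappa+\varepsilon}$ and is homogeneous of degree $-n-(\nu-\lambda)$.

For $\operatorname{Re}z\gg0$ and $\operatorname{Re}(\nu-\lambda)\ll0$, the kernel $Q_\kappa$ is locally integrable and so defines an SBO. In polar coordinates it continues to a meromorphic family of SBOs, with at most simple poles along the lines $\nu-\lambda=m\in\mathbb N$. Up to sign, the residue is the differential SBO
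$$\varphi\mapsto\int_{|\omega|=1}Q_\kappa(\omega)\,\varphi_m(\omega)\,d\omega,\tag{6.2}$$
where $\varphi_m$ is the Taylor term of degree $m$ at $0$.

If (6.2) vanishes at a given point, then the family restricted to the line $z=\mathrm{const}$ is holomorphic there. So $Q_\kappa$ extends to an SBO. If (6.2) does not vanish, then $Q_\kappa$ has no homogeneous extension to $\mathbb R^n$ [Hö, §3.2], and hence no equivariant one.

By parity, (6.2) vanishes unless $\kappa\equiv m+\varepsilon \pmod 2$. Let $R(\alpha,\beta)$ be the residue for this $\kappa$. The condition $\nu-\lambda\in\mathbb N$ means $\beta\in\Phi(\alpha)$, so
$$h(\alpha,\beta)=\delta(\alpha,\beta)+2-[\beta\in\Phi(\alpha)\text{ and }R(\alpha,\beta)\ne0].$$
A basis of SBOs consists of the differential ones and the extensions of those $Q_\kappa$ that extend. In view of Theorem A, Theorem B follows from the next statement.

**Proposition 2.** *Let $\beta\in\Phi(\alpha)$. Then $R(\alpha,\beta)=0$ if and only if $(\alpha,\beta)$ has type $(k,k)$ for some $k$.*

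### 6.2. The leading coefficient of the residue

Let $t=b_0$ vary as in §3, with $m$ fixed. Then $z=-2t-1-m$. The residue $R(t)$ is entire in $t$, and by §3 we have $R(t)=\ell(t)v_m(t)$ for a scalar function $\ell$. Testing (6.2) on $x_n^mw$ with $w\in W$ gives, up to a nonzero constant,
$$\ell(t)=\frac{C(-t)}{\Gamma\big(-t-\frac{m-\kappa}2\big)},\qquad C(\zeta)\,\mathrm{id}_W=\int_{|\omega|=1,\ \omega_n>0}\omega_n^{2\zeta-1}\ \mathrm{pr}\circ\sigma(e_n^{-1}\omega)|_W\,d\omega .$$

Substitute $\omega=(y,1)/\sqrt{1+|y|^2}$ with $y\in\mathbb R^d$. The integral becomes
$$\int_{\mathbb R^d}(1+|y|^2)^{-\zeta-d/2}\ \mathrm{pr}\circ\sigma\Big(\frac{1+e_n^{-1}y}{\sqrt{1+|y|^2}}\Big)\Big|_W\,dy.$$
This is the Harish-Chandra $C$-function of $\mathrm{Spin}(n,1)$ for the $\mathrm{Spin}(n)$-type $V$ and the $\mathrm{Spin}(d)$-type $W$. By Eguchi–Koizumi–Mamiuda [EKM], it is a nonzero constant times
$$\frac{\prod_{i=1}^s\Gamma(\zeta-b_i)\,\Gamma(\zeta+b_i)}{\prod_{i=1}^r\Gamma(\zeta-a_i+\frac12)\,\Gamma(\zeta+a_i+\frac12)}\times\begin{cases}1&d\text{ even},\\ 4^{-\zeta}\,\Gamma(2\zeta)&d\text{ odd}.\end{cases}$$

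Let $q(\alpha,\beta)$ be the order of vanishing of $\ell$ at $t=b_0$. Since $R$ is entire,
$$\operatorname{ord}_{t=b_0}R=q(\alpha,\beta)-p(\alpha,\beta)\ge0.\tag{6.3}$$

Recall that $b_1\in\mathbb Z+\frac{\varepsilon+d}2$ and $\kappa\equiv m+\varepsilon$. Counting the poles of the Gamma functions gives
$$q=[\,b_0-b_1\in\mathbb Z\,]\,c(b_0)-[\,d\text{ odd},\ 2b_0\in\mathbb N\,]+[\,b_0-b_1\in\mathbb Z+\tfrac d2,\ a_0>-b_0\,].\tag{6.4}$$
Here $c(b_0)$ is the number of terms $<b_0$ in the list $\pm a_1,\dots,\pm a_r$, minus the number of terms $\le b_0$ in the list $\pm b_1,\dots,\pm b_s$.

Call $(\alpha,\beta)$ *long* if $\beta$ satisfies the hypothesis of (F3) and $a_0>-b_0$. Call it *short* if $b_0-b_1\in\mathbb Z$ and one of the following mutually exclusive conditions holds. Each condition comes with a threshold $\theta$.

| Row | Condition | $\theta$ |
|---|---|---|
| 1 | $a_1<b_0$ | $+\infty$ |
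| 2 | $\lvert a_{i+1}\rvert<b_0<b_i$, where $1\le i<r$ | $b_i$ |
| 3 | $-a_i<b_0<-\lvert b_i\rvert$, where $1\le i\le s$ | $-\lvert b_i\rvert$ |
| 4 | $d$ odd and $-\lvert a_r\rvert<b_0<0$ | $-b_0$ |
| 5 | $d$ even and $\lvert b_0\rvert<\min(a_0,\lvert b_s\rvert)$ | $\lvert b_s\rvert$ |

We claim that
$$q(\alpha,\beta)=[\text{short}]+[\text{long}].\tag{6.5}$$
We evaluate (6.4) using $b\prec a$.

* Let $d$ be even and $b_0-b_1\in\mathbb Z$. Then $c=1$ on the intervals $(-a_i,-|b_i|)$, $c=-1$ on the intervals $[|b_i|,a_i)$, and $c=0$ elsewhere. The last bracket in (6.4) equals $1$ if $b_0\ge|b_s|$, equals $[a_0>|b_0|]$ if $|b_0|<|b_s|$, and equals $[\text{long}]$ otherwise.
* Let $d$ be odd and $b_0-b_1\in\mathbb Z$. Then $q=c(b_0)-[b_0\ge0]$. This is $1$ in rows 1–4 and $0$ elsewhere.
* Let $d$ be odd and $b_0-b_1\in\mathbb Z+\frac12$. Then $q=[a_0>-b_0]-[b_0\ge0]=[\text{long}]$.

In all other cases both sides of (6.5) vanish. This proves the claim.

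Next we have
$$(\alpha,\beta)\text{ has type }(k,k)\text{ for some }k\iff(\alpha,\beta)\text{ is short and }a_0<\theta.\tag{6.6}$$
To see this, insert $|a_0|$ and $|b_0|$ into the interlacing chain of $a$ and $b$. When $b_0<a_0<\theta$, rows 1–5 give the chain $f_0\succ c_0\succ\cdots$, with both degrees equal to $0,\ i,\ n-i,\ s+1,\ s$ respectively. Conversely, these cases exhaust $0\le k\le d$, and the BGG parameters of degree $k$ satisfy the inequalities of the corresponding row.

In type $(k,k)$ we therefore have $q\ge1$, while $p=0$ by (5.3). So $R(\alpha,\beta)=0$. By (6.3), it remains to prove that $p\ge q$ in all other cases.

### 6.3. The poles of the singular vector

Fix $a$ and $\beta$, and write $p(a_0)$ for $p(\alpha,\beta)$ as $a_0$ runs through $b_0+\frac12+\mathbb N$. Since $\tau v_m=v_{m-1}$, this function is nondecreasing. We show that each term of (6.5) produces a strict increase.

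To each term we attach a parameter $\gamma=(g;b')$ with
$$b'\prec a,\qquad b_0<g<a_0,\qquad \operatorname{Hom}(\Delta(\beta),\Delta(\gamma))\ne0.$$

* If the pair is long, take $\gamma=\bar\beta$ and use (F3). Then $g=-b_0$.
* If the pair is short and $a_0>\theta$, then $\beta$ is a BGG parameter. Take $\gamma$ of degree one less, with $g=\theta$, and use (F2). In rows 2, 3 and 5, $b'$ is obtained from $b$ by replacing $b_i$ (respectively $b_s$) by $\pm b_0$. In row 4, $b'=b$. The inequalities in the table give $b'\prec a$.

If the pair is both short and long, it lies in row 3, and the two values of $g$ are different. So it suffices to prove
$$p(g+\tfrac12)>p(g-\tfrac12).\tag{6.7}$$

Put $\alpha^*=(g+\frac12;a)$. By (3.1), $\Delta(\gamma)\subset M^{\le0}\subset M(\alpha^*)$, so $\operatorname{Sing}_\beta M^{\le0}\ne0$. We claim that
$$\operatorname{Sing}_\beta M(\alpha^*)=\operatorname{Sing}_\beta M^{\le0}.\tag{6.8}$$

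This is clear if $\delta(\alpha^*,\beta)=1$. Otherwise Theorem A shows that $(\alpha^*,\beta)$ has type $(s,s+1)$ and $\delta=2$. By (5.2) and (F2), $\gamma$ then has degree $s$.

* Suppose $d$ is odd. A long $\beta$ is not a BGG parameter, and a short $\beta$ of degree $s+1$ lies in row 4. Row 4 gives $|a_r|>c_s$, whereas type $(s,s+1)$ gives $|a_r|=|f_{s+1}|<c_s$. So this case does not occur.
* Suppose $d$ is even. Then $\bar\beta$ has degree $s-1$, so $\gamma$ comes from row 3 and $g=-|c_s|$. Now $g+\frac12=f_s\succ|c_s|$ forces $c_s=0$. Hence both $\Delta(\beta_s)$ and $\Delta(\bar\beta_s)$ are summands of $M^{\le0}$, and both sides of (6.8) have dimension two.

This proves (6.8). Since $M^{\le0}=\ker\tau$, we get $\tau D(\alpha^*,\beta)=0$. With $m=g-b_0$, this says that $(t-b_0)^{p(g+1/2)}v_{m-1}(t)$ vanishes at $t=b_0$. That is (6.7).

Proposition 2 and Theorem B follow. $\square$

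The proof also determines the normalization of $D(\alpha,\beta)$ in (C). The exponent $p(\alpha,\beta)$ is $0$ in type $(k,k)$ and is given by (6.5) otherwise.

## 7. Proof of Theorem C

Conjugation by $e_n$ is trivial on $G'$. Conjugation by $e_1e_n\in G$ acts on $G'$ as conjugation by a reflection. Hence, for any $\Pi$ and $\pi$,
$$h(\Pi^+,\pi)=h(\Pi^-,\pi),\qquad h(\Pi,\pi^+)=h(\Pi,\pi^-).\tag{7.1}$$

**Lemma 3.** *Let $\pi_0=(F')^*$. If $a_1>c_0$, then $h(I(\alpha),\pi_0)\le1$.*

*Proof.* Each open hemisphere is a copy of $G'/K'$, over which the bundle has fibre $V$ or $\bar V$. Since $a_1>c_0$, neither occurs in $\pi_0|_{K'}$. So an SBO into $\pi_0\subset J(\beta_0)$ is supported on the equator. Its distribution $u$ in (6.1) is then supported at $0$, and lies in a space of dimension at most one.

If $u=0$, the SBO is differential, and the corresponding map $\Delta(\beta_0)\to M(\alpha)$ factors through $F'$. This map is zero because $M(\alpha)$ is free over $U(\mathfrak n'_-)$. $\square$

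### 7.1. Linked infinitesimal characters

Put $h_{kj}=h(\Pi_k,\pi_j)$, for nonzero $\Pi_k$ and $\pi_j$. At most one of these two modules is reducible. In that case $h_{kj}$ is even by (7.1), and we must show $h_{kj}=2\,[\,j\in\{k-1,k\}\,]$. Otherwise we must show $h_{kj}=[\,j\in\{k-1,k\}\,]$.

*Upper bounds.* Finite-dimensional branching gives $h_{0j}=[j=0]$.

For $k\ge1$, $\Pi_k$ is a quotient of $I(\bar\alpha_k)$, or of $I(\alpha_r)$ if $k=r+1$. In either case $a_1=f_0>c_0$, so $h_{k0}\le1$ by Lemma 3. For $2\le k\le r$ we have $h_{k0}\le h(\bar\alpha_k,\beta_0)=0$ by Theorem B. For $k=r+1$ we have $h_{k0}=0$ by evenness.

For $k,j\ge1$, use (1.1) to write $\Pi_k$ as a quotient, and $\pi_j$ as a subrepresentation, of a principal series. Theorem B and (5.1) give
$$\begin{aligned}
h_{kj}&\le h(\alpha_{k-1},\beta_j)=[j=k]&&(k\le j\le s),\\
h_{kj}&\le h(\bar\alpha_k,\bar\beta_{j-1})=[j=k-1]&&(j<k\le r),\\
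h_{k,s+1}&\le h(\alpha_{k-1},\bar\beta_s)=3\,[k=s+1]&&(n\text{ even}),\\
h_{s+1,j}&\le h(\alpha_s,\bar\beta_{j-1})=3\,[j=s]&&(n\text{ odd}).
\end{aligned}$$
In the last two lines, evenness improves $3$ to $2$. These are all the required upper bounds.

*Lower bounds.* The function $h$ is subadditive on exact sequences, and $h_{k,k+1}=0$. Theorem B therefore gives
$$\begin{aligned}
3&=h(\alpha_k,\beta_k)\le h_{kk}+h_{k+1,k}+h_{k+1,k+1}&&(0\le k<s),\\
3&=h(\alpha_s,\beta_s)\le h_{ss}+h_{s+1,s}&&(n\text{ odd}),\\
3&=h(\alpha_{s+1},\bar\beta_s)\le h_{s+1,s}+h_{s+1,s+1}&&(n\text{ even}).
\end{aligned}$$
So every upper bound is attained. This proves part 1.

### 7.2. Infinitesimal characters that are not linked

The groups $H_i(\Pi,\pi)$ have long exact sequences in both variables and vanish for $i>n$. If $H_0(\Pi,\pi)$ is finite-dimensional, it is Hausdorff and its dual is $\operatorname{Hom}_{G'}(\Pi,\pi)$. Shapiro's lemma [CS, Theorems 7.5 and 7.7] gives
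$$H_i(I(\alpha),J(\beta))=H_i\big(\mathbb CZ\oplus\mathfrak n'_+,\ I(\alpha)\otimes E'_\beta\big)^{\mathrm{Spin}(d)}.$$

*Vanishing for principal series.* Taylor expansion at $o$ gives an exact sequence
$$0\to\mathcal S(\mathbb R^n)\otimes V\to I(\alpha)\to\operatorname{Hom}_{\mathbb C}(M(\alpha),\mathbb C)\to0,$$
where the Schwartz space is taken in the coordinates $y$. We compute the contribution of each end.

The $\mathfrak n'_+$-homology of $\mathcal S(\mathbb R^n)$ is $\mathcal S(\mathbb R)$, in degree zero. On it $Z$ acts, up to sign, by $y\partial_y+\mathrm{const}$. This operator is injective. Its cokernel has dimension two, because its index is $-1$ on the functions flat at $0$ on each half-line and $0$ on $\mathbb C[[y]]$. So the first term contributes $2[b\prec a]$ dimensions, in degree zero only.

The homology of the last term is dual to cohomology with coefficients in $M(\alpha)$. Only the $\mathfrak l'$-type $E'_\beta$ of $H^*(\mathfrak n'_+,M(\alpha))$ contributes. By the Casselman–Osborne lemma it comes from $M(\alpha)_\chi$, where $\chi$ is the infinitesimal character of $\Delta(\beta)$. By Proposition 1 it lies in degree zero. Since $Z$ acts semisimply, the last term contributes $\delta(\alpha,\beta)$ dimensions in each of the degrees $0$ and $1$, and nothing else.

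Thus $H_i(I(\alpha),J(\beta))$ is finite-dimensional and vanishes for $i\ge2$, and $\dim H_0-\dim H_1=2[b\prec a]$. Theorem B says that $\dim H_0=2[b\prec a]$. Hence $H_1=0$.

*Vanishing in general.* Suppose that $H_{i+1}$ vanishes on all pairs with the given infinitesimal characters. For irreducible $\Pi$ and $\pi$, choose embeddings $\Pi\subset I(\alpha)$ and $\pi^\vee\subset J(\beta)^\vee$. The long exact sequences give an injection $H_i(\Pi,\pi)\to H_i(I(\alpha),J(\beta))$.

By descending induction, $H_i=0$ for $i>0$ and $H_0$ is finite-dimensional, first on irreducible pairs and then on all pairs of finite length. So $h$ is additive in both variables. Also $h(\Pi_0,\pi)=0$, since the infinitesimal characters are not linked.

*The multiplicity formula.* Put
$$\psi(\pi)=h(I(\alpha),\pi)-[\pi|_{K'}:V]-[\pi|_{K'}:\bar V].$$
This function is additive. It vanishes on principal series, by Theorem B and Frobenius reciprocity. By (7.1) it satisfies $\psi(\pi^+)=\psi(\pi^-)$. So it remains to show that $\psi(\pi_j)=0$ for all $j$.

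By (1.1) for $G'$, we have $\psi(\pi_{j+1})=-\psi(\pi_j)$ for $0\le j\le s$. It therefore suffices to find one vanishing value.

* If $d$ is even, then $\pi_{s+1}=0$.
* If $d$ is odd and $a_1\le c_0$, then $\beta_1$ has $b_1=c_0$, so $b\not\prec a$. Hence all three terms of $\psi$ vanish on $J(\beta_1)$, and so also on $\pi_1$.
* If $d$ is odd and $a_1>c_0$, then $\psi(\pi_0)\in\{0,1\}$ by Lemma 3. But $\psi(\pi_0)=\pm\psi(\pi_{s+1})=\pm2\psi(\pi^+)$ is even, so it is zero.

This proves Theorem C. $\square$
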